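# Global well-posedness of the quasi-linear Korteweg–de Vries equation in $H^s(\mathbb R)$, $s>5/4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mietka proved that the Hamiltonian quasi-linear KdV equation is locally well-posed in $H^k(\mathbb R)$ for integers $k\ge4$. We prove well-posedness in $H^s(\mathbb R)$ for every real $s>5/4$. We also show that derivatives cannot blow up: a solution exists as long as its values stay in a compact subset of the domain of the coefficients. This gives global well-posedness for all data that are small in $H^1$, and for arbitrary data under a subcriticality condition.

## 1. Introduction

Let $I\ni0$ be an open interval, and let $\kappa,p\in C^\infty(I)$ with $\kappa>0$. We study
$$v_t+\partial_x p(v)+\partial_x\Big(\sqrt{\kappa(v)}\,\partial_x\big(\sqrt{\kappa(v)}\,v_x\big)\Big)=0,\qquad x\in\mathbb R. \tag{1}$$
At low regularity we read (1) in the equivalent form
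$$v_t+\partial_x\big(p(v)+\partial_x(\kappa(v)v_x)-\tfrac12\kappa'(v)v_x^2\big)=0. \tag{1'}$$
We may assume $p(0)=0$. Put $f(v)=-\int_0^vp$. Smooth solutions conserve
$$\mathcal M=\int v^2\,dx,\qquad \mathcal H=\int\big(\tfrac12\kappa(v)v_x^2+f(v)\big)dx .$$

**Previous results.** Mietka [M] proved local well-posedness of (1) in $H^k$ for integers $k\ge4$, on the line and on the circle. His continuation criterion is boundedness of the $H^4$ norm, and he suggested that $s>7/2$ should be within reach. Iandoli [I] treated a larger Hamiltonian class on the circle for $s>9/2$, and observed that his method gives $s>7/2$ for (1). The general theories of fully nonlinear KdV equations [CKS, AAW] need more regularity and are local in time. Much more is known for constant $\kappa$, see e.g. [KPV]. For general $\kappa$, I know of no well-posedness result with $s\le7/2$, and of no global well-posedness result at any regularity.

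**New results.** Let $\mathcal U^s=\{v\in H^s(\mathbb R):v(\mathbb R)\subset I\}$.

**Theorem 1.** *Let $s>5/4$. To each $v_0\in\mathcal U^s$ there correspond a time $T^*(v_0)\in(0,\infty]$ and a solution*
$$v\in C([0,T^*);\mathcal U^s)\cap C^1([0,T^*);H^{s-3})$$
*of (1) with $v(0)=v_0$. Neither depends on $s$, and the following hold.*

1. *If $v_0^n\to v_0$ in $H^s$ and $T<T^*(v_0)$, then $T^*(v_0^n)>T$ for large $n$, and $v^n\to v$ in $C([0,T];H^s)\cap C^1([0,T];H^{s-3})$.*
2. *If $v_0\in H^2$, every solution in $C([0,T];\mathcal U^2)$ with datum $v_0$ is a restriction of $v$. For $s<2$, $v$ is the unique limit of smooth solutions.*
3. *$\mathcal M$ and $\mathcal H$ are conserved.*
4. *As long as $v$ takes values in a compact set $J\subset I$, we have $\|v(t)\|_{H^s}\le Ce^{Ct}$ with $C=C(s,J,\|v_0\|_{H^s})$. If $T^*<\infty$, the range of $v$ lies in no compact subset of $I$.*

**Theorem 2.** *Let $s>5/4$ and $\Gamma(v)=\big|\int_0^v|u|\sqrt{\kappa(u)}\,du\big|$. In each of the following cases $T^*=\infty$ and $\|v(t)\|_{H^s}$ grows at most exponentially.*

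*(a) $\|v_0\|_{H^1}$ is smaller than a constant depending only on $\kappa$ and $p$.*

*(b) $v_0\in\mathcal U^s$ is arbitrary, and at both ends of $I$ we have $\Gamma(v)\to\infty$ and $\max(-f(v),0)=o(v^2\Gamma(v)^2)$.*

For example, (b) applies if $I=\mathbb R$, $\inf\kappa>0$ and $p(v)=o(|v|^5)$. One cannot replace $o$ by $O$, because finite-time blow-up occurs for $\kappa=1$, $p=v^5$ [MM]. We do not treat the circle or coefficients of finite smoothness, and we do not claim that $5/4$ is optimal.

**Method.** Section 2 flattens the dispersion by a solution-dependent change of variables, a classical device used for a degenerate KdV equation in [GHM]. The derivative of the new unknown solves a nonlocal equation of modified KdV type. The exponent $5/4$ corresponds to the $H^{1/4}$ theory of Kenig, Ponce and Vega [KPV].

Section 3 controls all Sobolev norms using only the conserved $H^1$ bound. It uses Kato's smoothing identity [K] with a weight built from the solution's own energy density. This is an interaction functional in the spirit of Tao [T] and Ifrim–Tataru [IT1].

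Sections 4 and 5 estimate differences of solutions. The nonlocal transport coefficient does not decay in space, so we include it in the linear flow.

**Quoted results.** We use the standard Sobolev product and Moser composition estimates, and the following two facts.

* The Kato–Ponce estimate [Ta, §3.6]: for $\sigma>0$,
$$\|[\langle D\rangle^\sigma\partial,b]g\|_2\lesssim\|b\|_{W^{1,\infty}}\|g\|_{H^\sigma}+\|b\|_{H^{1+\sigma}}\|g\|_\infty. \tag{2}$$
* The main theorem of [M] and the remark following it: if $I=\mathbb R$ and $v_0\in H^\infty=\bigcap_k H^k$, then (1) has a unique local $H^\infty$ solution, which continues as long as its $H^4$ norm is bounded.

## 2. The change of variables

Until Section 6.2 we assume
$$I=\mathbb R,\qquad \kappa'\text{ and }p\text{ have compact support},\qquad p(0)=p'(0)=0. \tag{H}$$
Let $m=\kappa^{1/3}$ and $W(v)=\int_0^vm$. Then $W$ is a diffeomorphism of $\mathbb R$. We regard functions of $v$ also as functions of $w=W(v)$. A dot denotes $d/dw$, and a prime on such a function denotes $d/dv$. Define
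$$\gamma=\dot m/m,\qquad S=\dot\gamma+\tfrac12\gamma^2,\qquad c=\dot p+\int_0^w\gamma\dot p .$$
These functions and all their derivatives are bounded, and $c(0)=0$. The transformed equation is
$$w_t+w_{yyy}=Vq,\qquad q=w_y,\qquad V=S(w)q^2-c(w)+A,\qquad A=-\frac12\int_{-\infty}^y\dot S(w)q^3\,dy'. \tag{3}$$

Consider pairs $(v,Y)$ with $v\in H^s$ and $Y_x=1/m(v)$. Associate with them the pairs $(w,X)$ given by $X=Y^{-1}$ and $w=W(v)\circ X$, so that $X_y=m(w)$.

**Lemma 3.** *For $s\ge1$ this is a homeomorphism onto the set of pairs $(w,X)$ with $w\in H^s$ and $X_y=m(w)$. Here $X$ and $Y$ carry the topology of locally uniform convergence. Each of $\|v\|_{H^s}$ and $\|w\|_{H^s}$ is bounded by a polynomial in the other.*

*Proof.* Write $s=n+\theta$ with $n$ an integer and $0\le\theta<1$. The maps $X$ are uniformly bi-Lipschitz. So $u\mapsto u\circ X$ is uniformly bounded on $L^2$ and $H^1$, and hence on $H^\theta$. It is jointly continuous in $(u,X)$ with values in $H^\theta$. For $u\in C_c^\infty$ this follows from convergence in $L^2$ and boundedness in $H^1$, and the general case follows by density.

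Now $\partial_y^nw=[(m(v)\partial_x)^nW(v)]\circ X$. By the product and Moser estimates, the bracket is a continuous, polynomially bounded function of $v\in H^s$ with values in $H^\theta$. The inverse map has the same form. ∎

**Lemma 4.** *Let $v\in C([0,T];H^2)$ solve (1). One can choose $Y(t,\cdot)$, continuous in $t$ and with $Y(0,0)=0$, so that $w\in C([0,T];H^2)$ solves (3). Moreover $X_t=mZ$, where*
$$Z=-\gamma q_y+\tfrac12(\dot\gamma+\gamma^2)q^2-\int_0^w\gamma\dot p+A. \tag{4}$$

*Proof.* By (1'), $v\in C^1H^{-1}$. The product and chain rules hold in $CH^1_{\rm loc}\cap C^1H^{-1}_{\rm loc}$, by mollification. This justifies the computations below.

First work in the variables $(t,x)$, with $\partial_y$ standing for $m\partial_x$ and $dy$ for $dx/m$. Then $\sqrt\kappa\,\partial_x=m^{1/2}\partial_y$ and $\sqrt\kappa\,v_x=m^{-1/2}q$. So (1) says
$$\partial_tW(v)=-\Pi_y,\qquad \Pi=p+q_y-\tfrac12\gamma q^2 .$$
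Differentiating (4) and using $\dot S=\ddot\gamma+\gamma\dot\gamma$ gives
$$Z_y=-\gamma q_{yy}+\gamma^2qq_y+\tfrac12\gamma\dot\gamma q^3-\gamma\dot pq=-\gamma\Pi_y .$$
Hence $\partial_t(1/m)=\gamma\Pi_y/m=-Z_x$. So there is a function $Y$ with $Y_x=1/m$, $Y_t=-Z$ and $Y(0,0)=0$.

For a test function $\psi$, and for $u=W(v)$ or $u=x$, an integration by parts gives
$$\frac d{dt}\int u\,\psi(Y)\frac{dx}m=\int(u_t+Z\partial_yu)\,\psi(Y)\frac{dx}m .$$
In the variables $(t,y)$ this means $X_t=mZ$ and $w_t=-\Pi_y+Zq$. The terms $\gamma qq_y$ cancel in the last expression, leaving (3). ∎

**The energy density.** If $F=mg$, where $g$ is a function of $v$, then $\dot F=\gamma F+g'$. Two more differentiations give
$$\dddot F-2S\dot F-\dot SF=m^{-2}g'''.$$
Take $g=2f+C_*v^2$, with $C_*$ so large that $F(w)\sim w^2$. Since $\dot c=m^{-2}p''$, the right side equals $-2\dot c$. For $H^\infty$ solutions of (3),
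$$(\partial_t+\partial_y^3)q^2=\big(3q_y^2+Vq^2+\tfrac12Sq^4\big)_y-\dot cq^3,$$
$$(\partial_t+\partial_y^3)F(w)=\Big(\tfrac32\ddot Fq^2+AF-\int_0^wc\dot F\Big)_y-\tfrac12(\dddot F-2S\dot F-\dot SF)q^3 .$$
The source terms cancel. So $e=q^2+F(w)\ge q^2$ satisfies
$$e_t+e_{yyy}=(3q_y^2+Ae+j)_y,\qquad j=\tfrac32Sq^4+(\tfrac32\ddot F-c)q^2-\int_0^wc\dot F. \tag{5}$$
In particular $\int e\,dy\sim\|w\|_{H^1}^2$ is conserved.

## 3. The $H^1$ norm controls all Sobolev norms

**Proposition 5.** *Let $s>1$. Every $H^\infty$ solution of (3) with $\|w(0)\|_{H^1}\le R$ satisfies*
$$\|w(t)\|_{H^s}\le Ce^{Ct}\|w(0)\|_{H^s},\qquad C=C(s,R).$$

Put $\sigma=s-1$ and $\omega(\xi)=\langle\xi\rangle^{2\sigma}$. It suffices to estimate $\|q\|_{H^\sigma}$.

For $0<\ell\le1$, the function $w(\ell^3t,\ell y)$ satisfies (3) and (5) with $(c,F)$ replaced by $(\ell^2c,\ell^2F)$. This rescaling multiplies $\int e$ by $\ell$ and preserves $\|w\|_\infty\lesssim R$. We may therefore assume
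$$\|q\|_2^2\le\int e\,dy\le\delta\le1,$$
where $\delta=\delta(\sigma,R)$ will be chosen small. Implicit constants in this section depend on $\sigma$ and on the bound for $\|w\|_\infty$, but not on $\ell$ or $\delta$.

### 3.1. Localization

Fix an even function $0\le\chi\in C_c^\infty(-1,1)$ with $\int\chi=1$. Set
$$\chi^z=\chi(\cdot-z),\qquad g^z=\chi^zq,\qquad h^z=\int_{z-5}^{z+5}g^{z'}dz',\qquad\rho(t,z)=\|g^z\|_{H^\sigma}^2 .$$
Then $h^z=q$ on $[z-4,z+4]$. By Plancherel in $z$,
$$\int\rho\,dz\sim\int\|h^z\|_{H^\sigma}^2dz\sim\|q\|_{H^\sigma}^2.$$
Using the unitary Fourier transform, define
$$\mathcal D(g,h)=\iint(|\xi|-|\eta|)^2(\omega(\xi)+\omega(\eta))\,|\hat g(\xi)|^2|\hat h(\eta)|^2\,d\xi\,d\eta .$$

For every $\xi_0\ge0$ we have Carlson's inequality
$$\|a\|_1^2\lesssim\|a\|_2\,\big\|(|\cdot|-\xi_0)a\big\|_2 . \tag{6}$$
To prove it, split the integral at $||\xi|-\xi_0|=L$, apply Cauchy–Schwarz and optimize in $L$. Now take $a=\hat h$ and $\xi_0=|\xi|$, square, and integrate against $\omega(\xi)|\hat g(\xi)|^2d\xi$. This gives
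$$\|g\|_{H^\sigma}^2\|\hat h\|_1^4\lesssim\|h\|_2^2\,\mathcal D(g,h). \tag{7}$$

**Lemma 6.** *We have*
$$\partial_t\rho=\partial_z\big(3\|\partial_yg^z\|_{H^\sigma}^2+A(t,z)\rho\big)+O\big(\mathcal D(h^z,h^z)+\|h^z\|_{H^\sigma}^2\big).$$

*Proof.* We estimate the error at $z=0$ and drop the superscripts. We may assume $h\neq0$. Write
$$n=\|h\|_2\le1,\qquad H=\|h\|_{H^\sigma},\qquad\Lambda=\|\hat h\|_1\gtrsim\|h\|_\infty,\qquad\mathcal D=\mathcal D(h,h).$$
Call a term *acceptable* if it is $O(\mathcal D+H^2)$. By (7) and $n\le\min(1,H)$, both $(1+\Lambda^4)H^2$ and $\Lambda^4$ are acceptable.

*Linear terms.* Since $(\partial_y+\partial_z)g^z=\chi^zq_y$,
$$\partial_tg^z=-(\partial_y+\partial_z)^3g^z+A(z)(\partial_y+\partial_z)g^z+\chi^z\partial_y\big((V-A(z))q\big).$$
Take the $H^\sigma$ inner product with $2g^z$. The terms with $\partial_y^3$ and $A(z)\partial_y$ vanish. The term $-3\partial_y^2\partial_z$ gives $3\partial_z\|\partial_yg^z\|_{H^\sigma}^2$, and $\partial_z^3$ gives $O(H^2)$. The term $A(z)\partial_z$ gives $\partial_z(A\rho)+O(\Lambda^3H^2)$.

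Let $\Omega=\omega(D)\partial_y$, which is skew-adjoint. The term $\partial_y\partial_z^2$ gives a multiple of
$$\int h\,(\chi\Omega\chi''-\chi''\Omega\chi)h\,dy.$$
This is $O(H^2)$, because the operator in parentheses has order $2\sigma$.

It remains to bound $\langle g,\chi\partial_y((V-A(0))q)\rangle_{H^\sigma}$.

*Lower-order nonlinear terms.* On $[-4,4]$ we have $w=w(0)+\int_0^yh$. For smooth $\beta$, $\psi\in C_c^\infty(-4,4)$ and $\theta\ge0$, the Moser and product estimates give
$$\|\psi\,(\beta(w)-\beta(w(0)))\|_{H^{1+\theta}}\lesssim\|h\|_{H^\theta},\qquad\|\psi\beta(w)h^3\|_{H^\sigma}\lesssim(1+\Lambda^3)H. \tag{8}$$
Fix such a $\psi$ equal to $1$ on $[-2,2]$. On that interval,
$$(V-A(0))q=\psi S(w)h^3+b_1h-c(w(0))h,\qquad b_1=\psi\,\big(A-A(0)-c(w)+c(w(0))\big).$$
The last term contributes $c(w(0))\langle g,\chi'h\rangle_{H^\sigma}=O(H^2)$. By the definition of $A$ and (8),
$$\|b_1\|_{W^{1,\infty}}\lesssim1+\Lambda^3,\qquad \|b_1\|_{H^{1+\sigma}}\lesssim(1+\Lambda^3)H.$$
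Write $\chi\partial_y(b_1h)=\partial_y(b_1g)-b_1\chi'h$. Then (2), an integration by parts and the product estimate bound the contribution of $b_1h$ by $C(1+\Lambda^4)H^2$.

*The cubic term.* The operator $\partial_y\chi\,\omega(D)\chi-\chi^2\Omega$ has order $2\sigma$. By (8), up to an acceptable error and a sign, we are left with
$$Q=\int b\,h^3\,\Omega h\,dy,\qquad b=\chi^2S(w),\qquad\|b\|_{H^1}\lesssim1,\qquad\|b\|_{H^{1+\sigma}}\lesssim1+H.$$
Put $a=|\hat h|$ and $a_\sigma=\langle\xi\rangle^\sigma a$. Symmetrizing in the four copies of $h$, and writing $\zeta=-\sum\xi_i$, we get
$$|Q|\lesssim\int_{|\xi_1|\ge\dots\ge|\xi_4|}|\hat b(\zeta)|\,\Big|\sum_{i=1}^4\xi_i\omega(\xi_i)\Big|\prod_{i=1}^4a(\xi_i)\,d\xi .$$
We estimate such integrals by Young's inequality, with two factors in $L^2$ and three in $L^1$.

If $|\xi_2|\le|\xi_1|/4$, then $|\zeta|\sim|\xi_1|$, and the multiplier is $O(\langle\zeta\rangle^{1+\sigma}\langle\xi_1\rangle^\sigma)$. This region contributes $O((1+H)H\Lambda^3)$. That is acceptable, since $H\Lambda^3\le\Lambda^4+\Lambda^2H^2$.

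In the remaining region we claim that
$$\Big|\sum\xi_i\omega(\xi_i)\Big|\lesssim\langle\xi_1\rangle^\sigma\langle\xi_2\rangle^\sigma\big(|\zeta|+|\xi_1|-|\xi_4|\big). \tag{9}$$
If no $\xi_i$ has sign opposite to $\xi_1$, then $|\zeta|\ge|\xi_1|$ and (9) is clear. Otherwise $|\xi_1+\xi_i|\le|\xi_1|-|\xi_4|$ for some $i\neq1$, and the sum of the other two frequencies has modulus at most $|\zeta|+|\xi_1+\xi_i|$. The function $\xi\omega(\xi)$ is odd and has derivative $O(\omega(\xi_1))$ on $|\xi|\le|\xi_1|$, so (9) follows.

Choose $\xi_0=n^{-2}\int|\xi|a^2\,d\xi$ and let $d(\xi)=||\xi|-\xi_0|$. Expanding the square in $\mathcal D$ about this mean gives
$$\tfrac12\mathcal D=H^2\|da\|_2^2+n^2\|da_\sigma\|_2^2 .$$
By (6), therefore, $\Lambda^2\lesssim n\mathcal D^{1/2}/H$ and $\|a_\sigma\|_1^2\lesssim H\mathcal D^{1/2}/n$. In particular $\Lambda\|a_\sigma\|_1\lesssim\mathcal D^{1/2}$.

Insert $|\xi_1|-|\xi_4|\le d(\xi_1)+d(\xi_4)$ in (9). The three resulting terms are bounded by
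$$\|\zeta\hat b\|_2\,H\,\|a_\sigma\|_1\Lambda^2\lesssim H\Lambda\,\mathcal D^{1/2},$$
$$\|\hat b\|_1\|da_\sigma\|_2\,H\Lambda^2\lesssim\mathcal D,\qquad\qquad\|\hat b\|_1\|da\|_2\,H\,\|a_\sigma\|_1\Lambda\lesssim\mathcal D.$$
All three are acceptable. ∎

### 3.2. Proof of Proposition 5

Let $\phi(z)=e^{-|z|}$ and $k=\phi*\chi^2$, so that $k\sim\phi$ and $|k''|\lesssim\phi$. Define
$$\Phi(t,z)=\delta+\int_{-\infty}^zk*e,\qquad\mathcal E=\int\Phi\rho\,dz,\qquad\mathcal G=\iint\phi(z-z')\,\mathcal D(g^z,g^{z'})\,dz\,dz'.$$
Then $\Phi\sim\delta$ and $\mathcal E\sim\delta\|q\|_{H^\sigma}^2$. By Cauchy–Schwarz, $\int\mathcal D(h^z,h^z)\,dz\lesssim\mathcal G$. So Lemma 6 gives
$$\mathcal E'\le\int\Big[(\Phi_t-A\Phi_z)\rho-3\Phi_z\|\partial_yg^z\|_{H^\sigma}^2\Big]dz+C\delta\mathcal G+C\|q\|_{H^\sigma}^2. \tag{10}$$
Since $e\ge q^2$, we have $\Phi_z\ge\int\phi(z-z')\|g^{z'}\|_2^2\,dz'$.

By (5), $\Phi_t=k*(3q_y^2+Ae+j)-k''*e$, and $|j|\lesssim1+q^4$. Since $\phi$ decreases in $|z|$,
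$$|k*(Ae)-A\,(k*e)|(z)\lesssim\int\phi(z-y)e(y)\Big|\int_z^y|q|^3\Big|\,dy\le\delta\,(\phi*|q|^3)(z).$$
We also have
$$\|\chi^{z}q_y\|_2^2=\|\partial_yg^{z}\|_2^2+\int\chi^z(\chi^z)''q^2,\qquad (k*q^4)(z)\le\int\phi(z-z')\|g^{z'}\|_\infty^2\,dz'.$$
Together these give
$$\Phi_t-A\Phi_z\le\int\phi(z-z')\Big(3\|\partial_yg^{z'}\|_2^2+C\|\widehat{g^{z'}}\|_1^4\Big)dz'+C.$$
By (7) and $\|g^{z'}\|_2^2\lesssim\delta$, the term $\|\widehat{g^{z'}}\|_1^4$ contributes $O(\delta\mathcal G)$ to (10).

Symmetrize the two main terms under $(z,\xi)\leftrightarrow(z',\eta)$. Their sum is
$$-\frac32\iint\phi(z-z')\iint(\xi^2-\eta^2)(\omega(\xi)-\omega(\eta))\,|\widehat{g^z}(\xi)|^2|\widehat{g^{z'}}(\eta)|^2\,d\xi\,d\eta\,dz\,dz'.$$
If $|\xi|\ge\max(1,|\eta|)$, then $\omega(\xi)-\omega(\eta)\gtrsim(|\xi|-|\eta|)|\xi|^{2\sigma-1}$. Hence there is $c_0>0$ such that, for all $\xi,\eta$,
$$(\xi^2-\eta^2)(\omega(\xi)-\omega(\eta))\ge c_0(|\xi|-|\eta|)^2(\omega(\xi)+\omega(\eta))-C.$$
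We conclude that
$$\mathcal E'\le-(c_0-C\delta)\mathcal G+C\|q\|_{H^\sigma}^2.$$
Fix $\delta\le c_0/C$, apply Gronwall's lemma and undo the scaling. ∎

## 4. The Airy equation with a transport term

In Sections 4 and 5 we fix $0<\epsilon<1/8$ and put
$$\sigma=\tfrac14+2\epsilon,\qquad\frac1r=\frac34+\epsilon,\qquad\frac1r+\frac2\nu=1.$$
Mixed norms are taken over $[0,T]\times\mathbb R$ with $T\le1$. Let $P_N$, $N=1,2,4,\dots$, be the standard inhomogeneous Littlewood–Paley projections, and write $u_N=P_Nu$. Define
$$\|u\|_{\mathcal X_N}=\|u\|_{L^\infty_tL^2_y}+N\|u\|_{L^\infty_yL^2_t}+N^{-\frac34-\epsilon}\|u\|_{L^2_yL^\infty_t}+N^{-\frac14-\epsilon}\|u\|_{L^4_yL^\infty_t},$$
$$\|u\|_{\mathcal X}^2=\sum_NN^{2\sigma}\|u_N\|_{\mathcal X_N}^2 .$$
If $P$ is a smooth frequency cutoff at scale $N$, Schur's test gives
$$N\|[P,b]\|_{L^2\to L^2}+\|[P,b]\partial_y\|_{L^2\to L^2}\lesssim\|b_y\|_\infty. \tag{11}$$

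The next lemma extends the smoothing and maximal estimates of [KPV] to a variable transport term. As in the wave packet constructions of [KTa], the coefficient enters through integrals along rays.

**Lemma 7.** *Let $N\ge2$ and $\lambda=N^{-1/2-\epsilon}$. Let $B\in C([0,T];L^\infty)$ be real, with spatial spectrum in $[-\lambda,\lambda]$, and suppose that*
$$|B|\le N\lambda,\qquad\int_0^T|B_y(t,z-3\xi^2t)|\,dt\le\frac\lambda N\quad\text{for all }z\in\mathbb R,\ \tfrac N{16}\le|\xi|\le16N. \tag{12}$$
*Put $L=\partial_t+\partial_y^3-B\partial_y-\frac12B_y$. If $u\in C^1([0,T];L^2)$ has spectrum in $N/2\le|\xi|\le2N$ and $Lu=G_1+G_2$, then*
$$\|u\|_{\mathcal X_N}\lesssim_\epsilon\|u(0)\|_2+\|G_1\|_{L^1_tL^2_y}+N^{-1/r}\|G_2\|_{L^{\nu'}_yL^2_t}.$$

*Proof.* By Bernstein's inequality, $\|\partial_y^nB\|_\infty\le N\lambda^{n+1}\le1$ for $n\ge1$. So the energy method gives a unitary propagator $U(t,t')$ for $L$, uniformly bounded on each $H^n$.

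Let $\tilde P=\varphi(D/N)$, where $\varphi$ is smooth, real and even, equals $1$ on $\frac18\le|\xi|\le8$, and is supported in $\frac1{16}\le|\xi|\le16$. Put $\mathcal Tu_0(t)=\tilde PU(t,0)u_0$.

**Step 1: local smoothing.** In this step $u$ may have any spectrum in $\operatorname{supp}\varphi(\cdot/N)$, and we may take it real. Let $\mathcal S=\|u\|_{L^\infty_yL^2_t}$ and $\vartheta(y)=\arctan(N(y-y_0)/M)$, with $M\ge1$. Then
$$\frac d{dt}\int\vartheta u^2+3\int\vartheta'u_y^2=\int(\vartheta'''-B\vartheta')u^2+2\int\vartheta uLu .$$
The function $u$ is the convolution of $u_y$ with a kernel that is $O(\langle Ny\rangle^{-2})$. Hence $N^2u(t,y_0)^2\lesssim M\int\vartheta'u_y^2\,dy$. Integrating in time and taking the supremum over $y_0$ gives
$$N^2\mathcal S^2\lesssim M\big(\|u\|_{L^\infty_tL^2_y}^2+\|uLu\|_{L^1_{t,y}}\big)+(N^2/M+MN^{1/2})\,\mathcal S^2 .$$
Fix $M$ large. For large $N$ the last term is absorbed. For bounded $N$, Bernstein's inequality gives $N\mathcal S\lesssim\|u\|_{L^\infty_tL^2_y}$. Combining with the $L^2$ energy identity,
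$$\|u\|_{L^\infty_tL^2_y}^2+N^2\mathcal S^2\lesssim\|u(0)\|_2^2+\|uLu\|_{L^1_{t,y}}.$$
By Hölder's inequality,
$$\|u\|_{L^\nu_yL^2_t}\le N^{-1/r}\big(\|u\|_{L^\infty_tL^2_y}+N\mathcal S\big). \tag{13}$$
These two bounds prove the lemma for the first two components of the $\mathcal X_N$ norm.

By (11), $\|L\mathcal Tu_0\|_{L^\infty_tL^2_y}\lesssim\|u_0\|_2$. So the same bounds apply to $\mathcal Tu_0$, and by duality
$$\|\mathcal T^*G\|_2\lesssim N^{-1/r}\|G\|_{L^{\nu'}_yL^2_t}. \tag{14}$$

**Step 2: a parametrix.** Fix $t'$ and $y'$. Put $h=t-t'$ and $\mu=\mu(t)=N^{-1}+(N|h|)^{1/2}$. We have
$$L\big(e^{i(y\xi+h\xi^3)}a\big)=e^{i(y\xi+h\xi^3)}(\mathcal A+\mathcal R)a,$$
$$\mathcal A=\partial_t-3\xi^2\partial_y-i\xi B,\qquad\mathcal R=3i\xi\partial_y^2+\partial_y^3-B\partial_y-\tfrac12B_y .$$
Write $a\in\Sigma$ if $|\partial_y^n\partial_\xi^la(t,y,\xi)|\le C_{nl}\lambda^n\mu^l$ for $N/16\le|\xi|\le16N$, with constants independent of $N$, $B$ and $t'$. Since $\xi/N$ and $B/(N\lambda)$ belong to $\Sigma$, and $N\lambda^2=N^{-2\epsilon}$, we have $\mathcal R\Sigma\subset N^{-2\epsilon}\Sigma$.

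For $\tau$ between $t'$ and $t$, let
$$y_\tau=y+3\xi^2(t-\tau),\qquad\Theta_\tau=\xi\int_\tau^tB(\tau',y_{\tau'})\,d\tau'.$$
Note that
$$\lambda|\partial_\xi y_\tau|\lesssim N\lambda|h|\le\mu,\qquad \lambda|\partial_\xi^2y_\tau|\lesssim\mu^2,\qquad \mu(\tau)\le\mu(t).$$
For $n\ge1$, $\partial_y^nB$ is the convolution of $B_y$ with a kernel of mass $O(\lambda^{n-1})$. So (12) bounds the integrals of $|\partial_y^nB|$ along rays by $C_n\lambda^n/N$. It follows that
$$|\partial_y^n\partial_\xi^l\Theta_\tau|\lesssim\lambda^n\mu^l\qquad(n+l\ge1).$$
The only term here with an undifferentiated $B$ occurs for $(n,l)=(0,1)$, and it is at most $N\lambda|h|\le\mu$. As $\Theta_\tau$ is real, $e^{i\Theta_\tau}$ satisfies the bounds of $\Sigma$ uniformly in $\tau$.

The solution of $\mathcal Aa=b$ with $a(t')=0$ is $\int_{t'}^te^{i\Theta_\tau}b(\tau,y_\tau,\xi)\,d\tau$. By the preceding bounds it lies in $\Sigma$ whenever $b$ does. Define
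$$a_0=e^{i\Theta_{t'}},\qquad\mathcal Aa_{n+1}=-\mathcal Ra_n,\qquad a_{n+1}(t')=0.$$
Then $\mathcal Aa_0=0$ and $a_n\in N^{-2n\epsilon}\Sigma$. A finite sum $a=\sum a_n\in\Sigma$ satisfies $a(t')=1$ and $(\mathcal A+\mathcal R)a\in N^{-100}\Sigma$.

With $d=y-y'$, set
$$E(t,y)=\frac1{2\pi}\int e^{i\Psi}a\,\varphi(\xi/N)\,d\xi,\qquad\Psi=\xi d+h\xi^3 .$$
Then $E(t')=\tilde P\delta_{y'}$. Three integrations by parts against $e^{i\xi d}$, each costing at most $CN^2$, give $\|\langle d\rangle^2LE\|_{H^5}\lesssim N^{-80}$.

Let $E_1=U(t,t')\tilde P\delta_{y'}-E$. Apply the energy estimates in $H^5$, $H^3$ and $H^1$ successively to $E_1$, $d\,E_1$ and $d^2E_1$, using $[L,y]=3\partial_y^2-B$. This gives $|E_1|\lesssim N^{-50}\langle d\rangle^{-2}$.

**Step 3: maximal estimates for $\mathcal T$.** We have $|\Psi''|\lesssim\mu^2$ and $|\Psi'''|\lesssim\mu^3$. Integrate by parts three times, using $e^{i\Psi}=(\mu+i\Psi')^{-1}(\mu+\partial_\xi)e^{i\Psi}$. The result is
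$$|E|\lesssim\int_{N/16\le|\xi|\le16N}\big\langle(d+3h\xi^2)/\mu\big\rangle^{-3}d\xi .$$
There are three cases.

* If $|d|\le1/N$, this is $O(N)$.
* If $|d|\ge\max(1/N,\,2000N^2|h|)$, then $|\Psi'|\ge|d|/2$ and $\mu\lesssim(|d|/N)^{1/2}$. We get $O(N(N|d|)^{-3/2})$.
* Otherwise $1/N\le|d|\lesssim N^2|h|\le N^2$. Then $\mu\lesssim(N|h|)^{1/2}$ and $|\Psi''|\sim N|h|$. We get $O(\mu/(N|h|))=O((N/|d|)^{1/2})$.

Thus $|E|+|E_1|\lesssim\mathsf k(d)$, where
$$\mathsf k(d)=N\langle Nd\rangle^{-1/2}\langle N^{-2}d\rangle^{-1}.$$
Applying $\tilde P$ preserves this bound. So the kernel of $\tilde PU(t,t')\tilde P$ is $O(\mathsf k(y-y'))$, uniformly in $t$ and $t'$.

Let $C_\alpha$ be the norm of $\mathcal T:L^2\to L^\alpha_yL^\infty_t$. The $\mathcal T\mathcal T^*$ argument and Young's inequality give $C_\alpha^2\lesssim\|\mathsf k\|_{\alpha/2}$. Hence
$$C_2\lesssim N^{3/4},\qquad C_4\lesssim(N\log N)^{1/4}.$$

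**Step 4: the forcing terms.** Since $\tilde Pu=u$ and $\tilde PLu=Lu$, Duhamel's formula reads
$$u(t)=\mathcal Tu(0)(t)+\mathcal T\mathcal T^*\big(1_{[0,t]}(G_1+G_2)\big)(t).$$
Let $\alpha\in\{2,4\}$. The terms with $u(0)$ and $G_1$ are bounded in $L^\alpha_yL^\infty_t$ by Step 3 and Minkowski's inequality.

For $G_2$ we use a dyadic decomposition of Rademacher–Menshov type. Let $2^n=N^3$. The interval $[0,t]$ is a union of at most one dyadic subinterval $\mathcal I$ of $[0,T]$ from each generation $1,\dots,n$, together with part of one interval of generation $n$. In each generation, bound the supremum over $\mathcal I$ by the $\ell^2$ sum. Since $\nu'\le2\le\alpha$, Minkowski's inequality and (14) bound the contribution of one generation by
$$C_\alpha\Big(\sum_{\mathcal I}\|\mathcal T^*(1_{\mathcal I}G_2)\|_2^2\Big)^{1/2}\lesssim C_\alpha N^{-1/r}\|G_2\|_{L^{\nu'}_yL^2_t}.$$
The partial interval contributes at most
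$$C_\alpha\Big(\sum_{\mathcal I}\|\tilde PG_2\|_{L^1(\mathcal I;L^2)}^2\Big)^{1/2}\le C_\alpha N^{-3/2}\|\tilde PG_2\|_{L^2_{t,y}}\lesssim C_\alpha N^{-1}\|G_2\|_{L^{\nu'}_yL^2_t}.$$
All logarithmic losses are absorbed by $N^\epsilon$. ∎

**Lemma 8.** *Let $A\in C([0,T];L^\infty)$ be real, with*
$$\|A\|_{L^\infty_{t,y}}+\|A_y\|_{L^r_yL^\infty_t}+\|A_y\|_{L^{4/3}_tL^\infty_y}\le K.$$
*Let $u\in\mathcal X\cap CH^1\cap C^1H^{-2}$ solve $u_t+u_{yyy}-Au_y=G$. If $T\le T_0(K)$, then*
$$\|u\|_{\mathcal X}\le C_0\big(\|u(0)\|_{H^\sigma}+\|G\|_{L^1_tH^\sigma}\big),$$
*where $C_0$ does not depend on $K$.*

*Proof.* The piece $u_N$ solves the same equation with right side $\tilde G_N=P_NG+[P_N,A]u_y$. By (11),
$$\|[P_N,A]\partial_yu_M\|_2\lesssim\min(1,M/N)\|A_y\|_\infty\|u_M\|_2.$$
Since $0<\sigma<1$, Schur's test gives
$$\Big(\sum_NN^{2\sigma}\|\tilde G_N\|_{L^1_tL^2_y}^2\Big)^{1/2}\lesssim\|G\|_{L^1_tH^\sigma}+KT^{1/4}\|u\|_{\mathcal X}.$$
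It therefore suffices to prove
$$\|u_N\|_{\mathcal X_N}\lesssim\|u_N(0)\|_2+\|\tilde G_N\|_{L^1_tL^2_y}$$
with a constant independent of $K$.

Let $B$ be a smooth truncation of $A$ to frequencies $|\xi|\le\lambda$. Then $|B|\lesssim K$ and $\|A-B\|_{L^r_yL^\infty_t}\lesssim K/\lambda$. By Hölder's inequality on an interval of length $3\xi^2$,
$$\int_0^T|B_y(t,z-3\xi^2t)|\,dt\lesssim KN^{-2/r}=KN^{-\epsilon}\,\lambda/N .$$
So (12) holds for $N\ge N_0(K)$. We have
$$Lu_N=\tilde G_N-\tfrac12B_yu_N+(A-B)\partial_yu_N.$$
The middle term is at most $T\|u_N\|_{\mathcal X_N}$ in $L^1_tL^2_y$. By (13),
$$N^{-1/r}\|(A-B)\partial_yu_N\|_{L^{\nu'}_yL^2_t}\lesssim K\lambda^{-1}N^{1-2/r}\|u_N\|_{\mathcal X_N}=KN^{-\epsilon}\|u_N\|_{\mathcal X_N}.$$
Apply Lemma 7. Both error terms are absorbed if $N_0$ is large and $T$ is small.

For $2\le N<N_0$, use Lemma 7 with $B=0$ and absorb $A\partial_yu_N$, whose $L^1_tL^2_y$ norm is $O(TKN_0\|u_N\|_{\mathcal X_N})$. For $N=1$, use the equation together with
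$$\|u_1\|_{\mathcal X_1}\lesssim\|u_1\|_{L^2_yL^\infty_t}\le\|u_1(0)\|_2+\|\partial_tu_1\|_{L^1_tL^2_y}.\qquad∎$$

## 5. Differences of solutions

Hölder's inequality gives
$$\|u_N\|_{L^4_{t,y}}^2\le\|u_N\|_{L^2_yL^\infty_t}\|u_N\|_{L^\infty_yL^2_t}\le N^{-1/4+\epsilon}\|u_N\|_{\mathcal X_N}^2,\qquad \|u_N\|_{L^{3r}_yL^\infty_t}\le N^{1/4+5\epsilon/3}\|u_N\|_{\mathcal X_N}.$$
With Bernstein's inequality, we obtain
$$\sum_N\Big(\|u_N\|_{L^4_yL^\infty_t}+\|u_N\|_{L^{3r}_yL^\infty_t}+\|u_N\|_{L^4_tL^\infty_y}\Big)\lesssim\|u\|_{\mathcal X}. \tag{15}$$
Interpolation between $L^2$ and $H^1$ gives
$$\|bu\|_{H^\sigma}\lesssim(\|b\|_\infty+\|b_y\|_2)\|u\|_{H^\sigma}. \tag{16}$$

**Lemma 9.** *Suppose $\|u^{(i)}\|_{\mathcal X}\le1$. Then each of*
$$u^{(1)}u^{(2)},\qquad u^{(1)}u^{(2)}u^{(3)}u^{(4)},\qquad u^{(1)}u^{(2)}\partial_yu^{(3)}$$
*is $O(T^{1/4})$ in both $L^1_tH^\sigma$ and $L^1_{t,y}$.*

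*Proof.* The first two cases follow from Hölder's inequality, the product estimate and the $L^4_tL^\infty_y$ bound in (15).

For the third, decompose the factors dyadically, and let $N_1\le N_2\le N_3$ be their frequencies in increasing order. The derivative costs at most $CN_3$. We recover this by placing the factor of frequency $N_3$ in $L^\infty_yL^2_t$.

Place the other two factors in $L^4_yL^\infty_t$ and sum over $N_1,N_2$ using (15). The result has spectrum in $|\xi|\lesssim N_3$ and $L^2_{t,y}$ norm $\lesssim\sum_i\|u^{(i)}_{N_3}\|_{\mathcal X_{N_3}}$. Since $\sigma>0$, the sum over $N_3$ is bounded in $L^2_tH^\sigma$.

For the $L^1_{t,y}$ bound, instead place the lowest frequency in $L^2_yL^\infty_t$ and the middle one in $L^2_{t,y}$. This gives $T^{1/2}N_1^{3/4+\epsilon}(N_1N_2N_3)^{-\sigma}$, which is summable because $3\sigma>3/4+\epsilon$. ∎

**Proposition 10.** *Let $w,\tilde w\in C([0,T_1];H^2)$ solve (3), with $H^{1+\sigma}$ norms at most $R$ on $[0,T_1]$. Then*
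$$\sup_{[0,T_1]}\|w-\tilde w\|_{H^\sigma}\le C(R,T_1)\,\|w(0)-\tilde w(0)\|_{H^\sigma}.$$

*Proof.* By iteration, it suffices to work on $[0,T]$ with $T\le T(R)$.

*Finiteness.* Both $u=w$ and $u=q$ satisfy $u\in L^\infty H^1$ and $u_t+u_{yyy}\in L^\infty L^2$. As in [KTz], split $[0,T]$ into $N$ equal intervals. On each of them, Lemma 7 with $B=0$ bounds the $\mathcal X_N$ norm of $u_N$ by $C_wN^{-1}$. Square summation gives $\|u_N\|_{\mathcal X_N}\le C_wN^{-1/2}$. The piece $N=1$ is handled as in Lemma 8.

Since $\sigma<1/2$, the series defining $\|u\|_{\mathcal X}$ converges uniformly in $T$. So $\|q\|_{\mathcal X}$ is finite and continuous in $T$, and its limit as $T\to0$ is $O(R)$.

*A uniform bound.* Suppose $\|q\|_{\mathcal X}\le M$. By (15) and $H^\sigma\subset L^3$, the coefficient $A$ of (3) satisfies the hypothesis of Lemma 8 with $K\lesssim M^3$. Differentiating (3) gives
$$q_t+q_{yyy}-Aq_y=3S(w)q^2q_y+\tfrac12\dot S(w)q^4-\dot c(w)q^2-c(w)q_y .$$
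Lemma 9 and (16) handle the first three terms on the right. For the last one we claim that
$$\|c(w)u_y\|_{L^1_tH^\sigma}\le C(R,M)\,T^{1/2}\|u\|_{\mathcal X}. \tag{17}$$

Since $c(0)=0$, (16) reduces this to an estimate for $wu_y$. By (3), $\|\partial_tP_1w\|_2\le C(R)$. For $N\ge2$, $w_N$ gains a factor $N^{-1}$ over $q_N$. Hence $\sum_N\|w_N\|_{L^2_yL^\infty_t}\le C(R,M)$. Moreover,
$$\|w_{N}\,\partial_yu_{N'}\|_{L^2_{t,y}}\lesssim\begin{cases}\|w_N\|_{L^2_yL^\infty_t}\|u_{N'}\|_{\mathcal X_{N'}},&N\le N',\\ \|q_N\|_{L^\infty_tL^2_y}\|u_{N'}\|_{L^4_tL^\infty_y},&N>N'.\end{cases}$$
Summing as in Lemma 9 proves (17).

For $T$ small depending on $M$, Lemma 8 now gives $\|q\|_{\mathcal X}\le C_0R+C(R,M)T^{1/4}$. Take $M$ to be a large fixed multiple of $R$. By continuity in $T$, we obtain $\|q\|_{\mathcal X}\lesssim R$ for $T\le T(R)$. The same holds for $\tilde q$.

*The difference.* The function $u=w-\tilde w$ solves
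$$u_t+u_{yyy}-Au_y=(A-\tilde A)\tilde q+\big[S(w)q^3-S(\tilde w)\tilde q^3\big]-\big[c(w)q-c(\tilde w)\tilde q\big].$$
For smooth $\beta$, write $\beta(w)-\beta(\tilde w)=\beta_1(w,\tilde w)u$ with $\beta_1$ smooth. Then
$$\beta(w)q^3-\beta(\tilde w)\tilde q^3=\beta(w)(q^2+q\tilde q+\tilde q^2)u_y+\beta_1\tilde q^3u .$$
By Lemma 9 and (16), this is at most $C(R)T^{1/4}\|u\|_{\mathcal X}$ in $L^1_tH^\sigma\cap L^1_{t,y}$.

Taking $\beta=S$ bounds the first bracket. Taking $\beta=\dot S$ bounds $\|A-\tilde A\|_\infty+\|(A-\tilde A)_y\|_2$ in $L^1_t$, so (16) bounds $(A-\tilde A)\tilde q$. The last bracket equals $c(w)u_y+c_1\tilde qu$, which is covered by (17), (16) and Lemma 9. Thus
$$\|u\|_{\mathcal X}\le C_0\|u(0)\|_{H^\sigma}+C(R)T^{1/4}\|u\|_{\mathcal X}.$$
Decreasing $T(R)$ completes the proof. ∎

## 6. Proofs of the theorems

### 6.1. Theorem 1 under (H)

We show that in this case the theorem holds with $T^*=\infty$.

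*Smooth data.* Let $v_0\in H^\infty$ and take Mietka's solution. Lemmas 3 and 4 and Proposition 5 give, for all $s>1$,
$$\|v(t)\|_{H^s}\le Ce^{Ct},\qquad C=C(s,\|v_0\|_{H^s}). \tag{18}$$
The case $s=4$ shows that $v$ is global. By Lemmas 3 and 4, (3) therefore has a global $H^\infty$ solution for every datum in $H^\infty$.

*Rough data for (3).* We use the Bona–Smith argument in the frequency envelope form of [IT2]. Given $s>5/4$, choose $\epsilon$ so that $1+\sigma\le s$. Fix any $T>0$.

For $w_0\in H^s$, let $w^N$ be the solution with datum $P_{\le N}w_0$, and put
$$b_N=N^{-1}\|P_{\le2N}w_0\|_{H^{s+1}}.$$
The map $w_0\mapsto(b_N)$ is Lipschitz from $H^s$ to $\ell^2$. Propositions 5 and 10 give
$$\|w^{2N}-w^N\|_{H^{s+1}}\lesssim Nb_N,\qquad\|w^{2N}-w^N\|_{H^\sigma}\lesssim N^{\sigma-s}b_N,$$
uniformly on $[0,T]$ and for $w_0$ in bounded subsets of $H^s$. Hence $\|P_M(w^{2N}-w^N)\|_{H^s}\lesssim\min(M/N,N/M)\,b_N$. By Schur's test, $w^N$ converges in $C([0,T];H^s)$ to a limit $w$, and
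$$\sup_{[0,T]}\|w-w^N\|_{H^s}^2\lesssim\sum_{N'\ge N}b_{N'}^2 .$$

The convergence is therefore uniform for $w_0$ in compact subsets of $H^s$. For fixed $N$, the map $w_0\mapsto w^N$ is continuous into $C([0,T];H^s)$, by interpolation between Propositions 5 and 10. So $w_0\mapsto w$ is continuous. By Proposition 10, any solution of (3) in $C([0,T];H^2)$ with datum $w_0$ equals $w$.

*Return to $v$.* For solutions of (1) in $C([0,T];H^2)$, the map $X$ is determined by $w$ through
$$X_y=m(w),\qquad X(0,0)=0,\qquad\frac d{dt}\int X\chi\,dy=\int mZ\chi\,dy,$$
with $\chi$ as in Section 3. By (4), the only term of the last integral that contains $q_y$ is
$$-\int\dot m(w)\chi q_y\,dy=\int(\dot m(w)\chi)_y\,q\,dy.$$
Since $H^{s-1}\subset L^3$, the whole integral is a continuous function of $w\in H^s$.

By Lemma 3, the smooth flow of (1) thus extends to a continuous map $H^s\to C([0,T];H^s)$, and solutions in $C([0,T];H^2)$ are unique. The extensions for different $s$ agree, by density.

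The spatial operator in (1') is continuous from $H^s$ to $H^{s-3}$. For the term $\kappa'(v)v_x^2$, this follows from $H^{s-1}\subset L^4$ if $s\le2$, and from the algebra property if $s>2$. So the limits solve (1') and depend continuously on the data in $C^1([0,T];H^{s-3})$. The conservation laws and (18) pass to the limit.

### 6.2. Theorem 1 in general

Replacing $x$ by $x-p'(0)t$, we may assume $p'(0)=0$. This changes $\mathcal H$ only by a multiple of $\mathcal M$.

Let $J\subset I$ be a compact interval whose interior contains $0$ and $v_0(\mathbb R)$. Choose coefficients satisfying (H) that agree with $\kappa$ and $p$ on $J$. Let $v^J$ be the corresponding global solution, and let $T_J\in(0,\infty]$ be the first time its range meets $\partial J$.

If $T<T_J$, the solutions with data near $v_0$ in $H^s$ also take values in the interior of $J$ on $[0,T]$. They therefore solve (1), as well as the modified equation for any $J'\supset J$. Uniqueness of smooth solutions and density give $v^J=v^{J'}$ on $[0,T_J)$.

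Put $T^*=\sup_JT_J$, and $v=v^J$ on $[0,T_J)$. Assertions 1 and 3 and the bound in assertion 4 follow from Section 6.1. So does assertion 2, because a function in $C([0,T];\mathcal U^2)$ has its range in the interior of some $J$. Finally, if $v$ stays in a compact subset of $I$ on $[0,T^*)$, choose $J$ containing that set in its interior. Then $T_J=\infty$. ∎

### 6.3. Proof of Theorem 2

By assertion 4 of Theorem 1, it suffices to confine $v$ to a compact subset of $I$.

(a) Fix $a>0$ with $[-a,a]\subset I$. As long as $|v|\le a$, conservation of $\mathcal M$ and $\mathcal H$ gives
$$\|v(t)\|_\infty\le\|v(t)\|_{H^1}\le C_a\|v_0\|_{H^1}.$$
If $\|v_0\|_{H^1}$ is small, the right side is below $a/2$. By continuity, $|v|\le a/2$ throughout.

(b) Let $\mathcal K(t)=\int\kappa(v)v_x^2\,dx$. By Cauchy–Schwarz, $\|\Gamma(v)\|_\infty^2\le\mathcal M\mathcal K$. For every $\eta>0$, the hypothesis gives $f\ge-\eta v^2\Gamma^2-C_\eta v^2$ on $I$. Hence
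$$\mathcal H\ge\big(\tfrac12-\eta\mathcal M^2\big)\mathcal K-C_\eta\mathcal M .$$
Taking $\eta$ small bounds $\mathcal K$, and therefore $\|\Gamma(v)\|_\infty$, uniformly on $[0,T^*)$. Since $\Gamma\to\infty$ at both ends of $I$, $v$ stays in a compact subset of $I$. ∎
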